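\documentclass[11pt]{amsart}
\usepackage{amsopn,amssymb}

\newcommand{\nc}{\newcommand}
\nc{\ggo}{\mathfrak{g}} \nc{\hg}{\mathfrak{h}} \nc{\kg}{\mathfrak{k}}
\nc{\pg}{\mathfrak{p}} \nc{\fg}{\mathfrak{f}} \nc{\bg}{\mathfrak{b}}
\nc{\RR}{\mathbb{R}} \nc{\wca}{\mathcal{W}} \nc{\fca}{\mathcal{F}}
\nc{\la}{\langle} \nc{\ra}{\rangle} \nc{\vp}{\varphi}
\nc{\unm}{\tfrac{1}{2}} \nc{\unc}{\tfrac{1}{4}}
\nc{\ddt}{\tfrac{{\rm d}}{{\rm d}t}} \nc{\dpar}{\tfrac{\partial}{\partial t}}
\nc{\Riem}{\operatorname{Rm}} \nc{\ricci}{\operatorname{Rc}}
\nc{\Ricci}{\operatorname{Ric}} \nc{\scalar}{\operatorname{R}}
\nc{\ad}{\operatorname{ad}} \nc{\Ad}{\operatorname{Ad}}
\nc{\tr}{\operatorname{tr}} \nc{\II}{\operatorname{II}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

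\title[Strong uniqueness of the Ricci flow]{Strong uniqueness of the Ricci flow and the singularities of homogeneous solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension, a Ricci flow by complete metrics starting at a metric of bounded curvature and positive injectivity radius agrees with Shi's solution for as long as the latter exists. No curvature bound is assumed at positive times. In particular, $\RR^n$ stays flat, and every complete Ricci flow starting at a nilmanifold, or at any homogeneous manifold, is homogeneous. This is obtained by showing that Perelman's entropy is monotone along complete Ricci flows of unbounded curvature. We also prove that a homogeneous solution with finite extinction time collapses the fibers of a homogeneous fibration, and that the rescaled fibers converge to a single Einstein metric.
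\end{abstract}

\maketitle

\section{Introduction}

The Ricci flow is expected to preserve every symmetry of the starting metric. On a noncompact manifold this depends on uniqueness, which is delicate: the heat equation on $\RR^n$ has nonzero solutions with zero initial data. For this reason the study of nilmanifolds in \cite{nil}, like later work on homogeneous spaces, is restricted to invariant solutions, or equivalently to those of bounded curvature. It is pointed out in \cite[Section 5]{nil} that the justification is circular in the absence of a general uniqueness theorem.

Let $M$ be a connected $n$-manifold. By a {\it complete Ricci flow} we mean a smooth solution on $M\times[0,T]$ to
$$
\dpar g(t)=-2\ricci(g(t))
$$
such that each $g(t)$ is complete. Nothing is assumed about its curvature at infinity. Our results, valid for all $n$, are the following.

\begin{itemize}
\item If $g(0)$ has bounded curvature and positive injectivity radius, then $g(t)$ coincides with the bounded curvature solution for as long as the latter exists (Theorem \ref{uniq}).

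\item In particular, a complete Ricci flow starting at the Euclidean metric on $\RR^n$ is static, and one starting at a homogeneous metric is homogeneous.

\item If the scalar curvature of $g(0)$ is bounded below, then Perelman's entropy satisfies $\mu(g(t),\tau)\geq\mu(g(0),\tau+t)$ (Theorem \ref{mono}). If, in addition, the entropy of $g(0)$ is almost Euclidean at small scales, then $|\Riem(g(t))|\leq\alpha/t$ for a definite time (Theorem \ref{curv}).

\item If a homogeneous solution on $G/H$ becomes singular at a time $T<\infty$, then there is a compact subgroup $H\subset K\subset G$ such that $g(t)$ converges to a metric on $G/K$, and $(T-t)^{-1}g(t)|_{K/H}$ converges to an Einstein metric. No subsequences are needed (Theorem \ref{sing}).
\end{itemize}

Solutions of bounded curvature exist by \cite{Shi} and are unique among themselves by \cite{ChnZhu} (see also \cite{Kts}). Uniqueness among all complete solutions, known as {\it strong uniqueness}, was proved by B.-L. Chen \cite{Chn} for noncollapsed initial metrics of bounded curvature in dimension $2$, and in dimension $3$ if the curvature is also nonnegative. He asked whether it holds on $\RR^n$ for $n\geq4$. Surfaces are completely understood by \cite{Tpp}. In higher dimensions, the results we know of impose a condition at positive times, such as $\mathcal L$-completeness \cite{ChgZhg} or a bound $|\Riem|\leq\alpha/t$ \cite{Lee}. We answer Chen's question in the affirmative. Arbitrary complete initial metrics are not covered by our method.

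The approach is as follows. Perelman's monotonicity formula \cite{Prl} involves the conjugate heat equation, but the cutoff functions available on a general complete flow only have the right sign for the forward heat operator $\Box=\dpar-\Delta$. We therefore write the Fisher information as a supremum over test functions $h$, and let $h$ evolve forward. If $\Box h=0$ and $\tau'=-1$, then
\begin{equation}\label{Z}
Z:=\tau^2\scalar-2\tau\Delta h-|\nabla h|^2-\tfrac n2\tau
\quad\mbox{satisfies}\quad
\Box Z=2\left|\tau\ricci-\nabla^2h-\unm g\right|^2 .
\end{equation}
The main point is that $\nabla^2h$ is automatically square integrable against a conjugate heat flow, and this is enough to bound $Z$ from below. Identity (\ref{Z}) is the forward counterpart of Perelman's, in the spirit of \cite{Tpp2,Ltt}, and we do not claim it as new. The use of forward estimates weighted by conjugate heat flows is suggested by \cite{Bml}. Entropy monotonicity without curvature bounds was known for shrinking solitons \cite{LiWng}.

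For a homogeneous solution with finite extinction time, B\"ohm \cite{Bhm} proved that the singularity is of type I and that blow-ups subconverge to a compact Einstein manifold times a flat factor. As far as we know, it remained open whether the limit depends on the subsequence and whether the Einstein factor is the fiber of a homogeneous fibration. We settle both points by varying Lie brackets as in \cite{nil,homRF}. For immortal and ancient homogeneous solutions we refer to \cite{BhmLfn,KrsPdc}.

\section{Some technical background}\label{back}

Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow, with distance $d_t$ and balls $B_t$. Integrals over $M$ are taken with respect to the volume form at the relevant time. We use two known facts, neither of which requires bounded curvature.

\begin{itemize}
\item[(a)] \cite[Corollary 2.3]{Chn} If $\scalar\geq-k_0$ at $t=0$, with $k_0\geq0$, then $\scalar\geq-k_0$ for all $t$.

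\item[(b)] \cite[Lemma 8.3]{Prl} If $\ricci\leq(n-1)r^{-2}$ on $B_t(x_0,r)$, then $\Box d_t(\cdot,x_0)\geq-C_n/r$ outside this ball, in the barrier sense. If the same bound also holds on $B_t(x,r)$, then $\ddt d_t(x,x_0)\geq-C_n/r$.
\end{itemize}

\begin{lemma}\label{cut}
Fix $x_0\in M$.
\begin{itemize}
\item[(i)] The set $\{(x,t):d_t(x,x_0)\leq A\}$ is relatively compact for every $A>0$.

\item[(ii)] There are compactly supported Lipschitz functions $\vp=\vp_A:M\times[0,T]\to[0,1]$, increasing to $1$ as $A\to\infty$, and a constant $C$ independent of $A\geq1$, such that $|\nabla\vp|\leq C/A$ and, for almost every $t$,
\begin{equation}\label{weak}
\int\big(\zeta\,\partial_t\vp+\la\nabla\vp,\nabla\zeta\ra\big)\leq\frac CA\int\zeta
\end{equation}
for all locally Lipschitz $\zeta\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $s$, the closure of $B_s(x_0,3A)$ is compact, so $g(t)\geq\unc g(s)$ on it for $t$ near $s$. For these $t$, a curve from $x_0$ leaving this ball has $g(t)$-length greater than $A$. Part (i) follows by covering $[0,T]$ with finitely many such intervals.

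By (i), $\rho:=d_t(\cdot,x_0)$ is locally Lipschitz in $(x,t)$ and the curvature is bounded on $\{\rho\leq1\}$. By (b), $\Box\rho\geq-C$ almost everywhere on $\{\rho\geq1\}$. Since $\rho(\cdot,t)$ is locally semiconcave away from $x_0$, its distributional Laplacian is at most its pointwise one. It thus suffices to take $\vp=\eta(\rho/A)$, where $\eta$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
\end{proof}

Assume from now on that $\scalar\geq-k_0$. Fix $t_1\in(0,T]$ and $w\in C_c^\infty(M)$ with $\int w^2=1$ at time $t_1$. For a smooth relatively compact domain $\Omega$ containing the support of $w$, let $u_\Omega$ solve
\begin{equation}\label{conj}
-\partial_tu=\Delta u-\scalar u,\qquad u(t_1)=w^2,
\end{equation}
on $\Omega\times[0,t_1]$ with Dirichlet boundary condition. These functions increase with $\Omega$, have integral at most $1$, and are bounded by $e^{k_0T}\max w^2$. They therefore converge to a smooth bounded solution $u$ to (\ref{conj}) on $M\times[0,t_1]$, which is positive for $t<t_1$.

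\begin{lemma}\label{u}
Let $0\leq s<t_1$, and let $Y,f$ be smooth functions on $M\times[s,t_1]$.
\begin{itemize}
\item[(i)] $\int u=1$ at every time.

\item[(ii)] If $Y\geq0$ and $\Box Y\geq0$, then
$$
\int Yu\,\Big|_s+\int_s^{t_1}\!\!\int(\Box Y)u\leq\int Yu\,\Big|_{t_1}.
$$

\item[(iii)] If $\Box f\leq0$, $f(s)\leq0$ and $\int_s^{t_1}\!\int(f^+)^2u<\infty$, then $f\leq0$.
\end{itemize}
\end{lemma}

\begin{remark}
Part (iii) is a weighted form of the classical $L^2$ maximum principle (see \cite{KrpLi}).
\end{remark}

\begin{proof}
We have $\ddt\int\vp u=\int(u\,\partial_t\vp+\la\nabla\vp,\nabla u\ra)\leq C/A$ by (\ref{weak}). Integrating over $[s,t_1]$ and letting $A\to\infty$ gives $1\leq\int u(s)$, which proves (i).

The outer normal derivative of $u_\Omega$ is nonpositive, so $\ddt\int_\Omega Yu_\Omega\geq\int_\Omega(\Box Y)u_\Omega$. Part (ii) follows by monotone convergence.

For (iii), set $F=f^+$. Integration by parts gives
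\begin{align*}
\ddt\int\vp^2F^2u\leq\int\Big(&2\vp F^2u\,\partial_t\vp-2\vp^2|\nabla F|^2u\\
&-4\vp Fu\la\nabla F,\nabla\vp\ra+2\vp F^2\la\nabla\vp,\nabla u\ra\Big).
\end{align*}
We apply (\ref{weak}) to the first term with $\zeta=2\vp F^2u$. The terms containing $\nabla u$ cancel, and
\begin{align*}
\ddt\int\vp^2F^2u&\leq\frac{2C}A\int F^2u
-\int\big(2\vp^2|\nabla F|^2+8\vp F\la\nabla F,\nabla\vp\ra+2F^2|\nabla\vp|^2\big)u\\
&\leq\Big(\frac{2C}A+\frac{6C^2}{A^2}\Big)\int F^2u .
\end{align*}
Integrating from $s$ and letting $A\to\infty$, we get $F^2u\equiv0$, and so $F\equiv0$.
\end{proof}

\section{The entropy of a complete Ricci flow}\label{ent}

Recall that Perelman's entropy $\mu(g,\tau)$ is the infimum of
$$
\wca(g,w,\tau):=\int\Big(\tau\big(4|\nabla w|^2+\scalar w^2\big)-w^2\log w^2\Big)-\tfrac n2\log(4\pi\tau)-n
$$
over all $w\in C_c^\infty(M)$ with $\int w^2=1$. Compactly supported Lipschitz functions give the same infimum.

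\begin{theorem}\label{mono}
Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow such that the scalar curvature of $g(0)$ is bounded below. Then
$$
\mu(g(t_1),\tau_1)\geq\mu(g(0),\tau_1+t_1),\qquad\forall t_1\in(0,T],\quad\tau_1>0.
$$
\end{theorem}

For the proof, let $w$ and $u$ be as in Section \ref{back} and set $\tau=\tau(t):=\tau_1+t_1-t$. Define
$$
\fca(t):=\int\Big(\frac{|\nabla u|^2}u+\scalar u\Big)\in[-k_0,\infty],\quad t<t_1,
\qquad \fca(t_1):=\int\big(4|\nabla w|^2+\scalar w^2\big),
$$
and let $\Gamma:=\tau_1^2\fca(t_1)-\frac n2\tau_1$.

\begin{lemma}\label{fisher}
$\tau(s)^2\fca(s)-\frac n2\tau(s)\leq\Gamma$ for all $s\in[0,t_1)$.
\end{lemma}

\begin{proof}
Take $h(s)\in C_c^\infty(M)$ and extend it to a smooth bounded solution to $\Box h=0$ on $M\times[s,t_1]$, as a limit of solutions to Dirichlet problems. Along any Ricci flow,
$$
\Box\scalar=2|\ricci|^2,\qquad\Box\Delta h=2\la\ricci,\nabla^2h\ra,\qquad\Box|\nabla h|^2=-2|\nabla^2h|^2,
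$$
and (\ref{Z}) follows by expanding the square. We show that $Z$ is bounded below by applying Lemma \ref{u} four times. Double integrals are over $M\times[s,t_1]$.
\begin{enumerate}
\item Part (ii) with $Y=\sup h^2-h^2$ gives $\iint|\nabla h|^2u<\infty$.

\item The function $(1+|\nabla h|^2)^{1/2}$ is a subsolution by Kato's inequality, and it is bounded at time $s$. By step (1) and part (iii), $|\nabla h|$ is bounded.

\item Part (ii) with $Y=\sup|\nabla h|^2-|\nabla h|^2$ gives $\iint|\nabla^2h|^2u<\infty$.

\item Choose $C_0$ with $Z(s)\geq-C_0$. The function $f=-Z-C_0$ is a subsolution, and $f^+\leq C(1+|\Delta h|)$ by step (2) and the lower bound on $\scalar$. By step (3) and part (iii), $Z\geq-C_0$.
\end{enumerate}
We may now take $Y=Z+C_0$ in part (ii). The constant cancels by part (i), so
$$
\int Zu\,\Big|_s\leq\int Zw^2\,\Big|_{t_1}
=\int\Big(\tau_1^2\scalar w^2+4\tau_1w\la\nabla h,\nabla w\ra-|\nabla h|^2w^2\Big)-\tfrac n2\tau_1\leq\Gamma .
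$$
Writing $h(s)=\tau(s)\psi$, we have shown that at time $s$,
\begin{equation}\label{dual}
\tau^2\int\Big(\scalar u+2\la\nabla\psi,\nabla u\ra-|\nabla\psi|^2u\Big)-\tfrac n2\tau\leq\Gamma
\end{equation}
for all $\psi\in C_c^\infty(M)$. By approximation this also holds for Lipschitz $\psi$ of compact support.

Take $\psi=\vp^2\ell$, where $\ell:=\log^+(ju)$ and $j\geq1$. The function $\ell$ is bounded, and for $0<\theta<1$ we have almost everywhere
\begin{align*}
2\la\nabla\psi,\nabla u\ra-|\nabla\psi|^2u
&=\Big((2\vp^2-\vp^4)|\nabla\ell|^2+4\vp(1-\vp^2)\ell\la\nabla\vp,\nabla\ell\ra-4\vp^2\ell^2|\nabla\vp|^2\Big)u\\
&\geq\Big((1-\theta)\vp^2|\nabla\ell|^2-(4+4/\theta)\,\ell^2|\nabla\vp|^2\Big)u .
\end{align*}
The lemma follows from (\ref{dual}) by letting $A\to\infty$, then $\theta\to0$, and then $j\to\infty$.
\end{proof}

\begin{lemma}\label{shannon}
The function $u\log u$ is integrable at time $0$, and $S(t):=-\int u\log u$ satisfies
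$$
S(0)\leq S(t_1)+\int_0^{t_1}\fca(t)\,dt .
$$
\end{lemma}

\begin{proof}
Let $\beta(u):=\int_0^u\log^+(jr)\,dr$. Then $\beta''\leq1/u$ and $u\beta'-\beta=(u-1/j)^+$. Moreover $0\leq\beta(u)\leq C_ju$, since $u$ is bounded. By (\ref{conj}) and (\ref{weak}),
\begin{align*}
\ddt\int\vp\beta(u)
&=\int\big(\beta\,\partial_t\vp+\la\nabla\vp,\nabla\beta\ra\big)+\int\vp\big(\beta''|\nabla u|^2+\scalar(u-1/j)^+\big)\\
&\leq\frac{CC_j}A+\int\vp\Big(\frac{|\nabla u|^2}u+\scalar u\Big)+k_0\int\min(u,1/j).
\end{align*}
As $\fca$ is bounded by Lemma \ref{fisher}, we may integrate in time and let $A\to\infty$, obtaining
$$
\int\beta(u)\,\Big|_{t_1}-\int\beta(u)\,\Big|_0\leq\int_0^{t_1}\fca\,dt+k_0\int_0^{t_1}\!\!\int\min(u,1/j).
$$
By Lemma \ref{u}, (i), the left side is unchanged if $\beta(u)$ is replaced by $\beta(u)-(\log j-1)u$. These integrable functions decrease to $u\log u$ as $j\to\infty$, and the last integral tends to $0$. The lemma follows by monotone convergence.
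\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}]
Put $\tau_0:=\tau_1+t_1$. At time $0$, the functions $|\nabla u|^2/u$, $\scalar u$ and $u\log u$ are integrable. Testing $\mu(g(0),\tau_0)$ with the normalization of $\vp_A\sqrt u$ and letting $A\to\infty$, we get
$$
\mu(g(0),\tau_0)\leq\tau_0\fca(0)+S(0)-\tfrac n2\log(4\pi\tau_0)-n .
$$
Lemma \ref{fisher} says that $\fca\leq\Gamma/\tau^2+n/(2\tau)$. Together with Lemma \ref{shannon} this gives
$$
\tau_0\fca(0)+S(0)\leq\frac\Gamma{\tau_0}+\frac n2+S(t_1)+\Gamma\Big(\frac1{\tau_1}-\frac1{\tau_0}\Big)+\frac n2\log\frac{\tau_0}{\tau_1}.
$$
Since $\Gamma/\tau_1+n/2=\tau_1\fca(t_1)$, we conclude that $\mu(g(0),\tau_0)\leq\wca(g(t_1),w,\tau_1)$, and $w$ was arbitrary.
\end{proof}

\section{Ricci flow starting at a metric of bounded geometry}\label{bdd}

\subsection{A curvature estimate}
With Theorem \ref{mono} at hand, the point-picking argument of \cite[Section 10]{Prl} applies to complete flows of unbounded curvature.

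\begin{theorem}\label{curv}
For each $\alpha>0$ there is $\delta=\delta(n,\alpha)>0$ with the following property. Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow such that $g(0)$ has scalar curvature bounded below and $\mu(g(0),\tau)\geq-\delta$ for all $\tau\in(0,2T]$. Then
$$
|\Riem(g(t))|\leq\frac\alpha t,\qquad\forall t\in(0,T].
$$
\end{theorem}

\begin{proof}
By Theorem \ref{mono}, $\mu(g(t),\tau)\geq-\delta$ whenever $t,\tau\leq T$. Call $(x,t)$ {\it bad} if $|\Riem|(x,t)>\alpha/t$. Suppose that there is a bad point $(x_0,t_0)$, and fix a large $A$.

Starting at $(x_0,t_0)$, we pass from a bad point $(x,t)$ of curvature $Q$ to a bad point $(x',t')$ satisfying
$$
t'\leq t,\qquad d_{t'}(x',x_0)\leq d_t(x,x_0)+AQ^{-1/2},\qquad|\Riem|(x',t')>4Q,
$$
whenever there is one. The distances to $x_0$ stay bounded, so the process stops by Lemma \ref{cut}, (i). Let $(\bar x,\bar t)$ be the last point, with curvature $Q>\alpha/\bar t$, and let $\bar d:=d_{\bar t}(\bar x,x_0)$. Points with $t\geq\bar t/2$ that are not bad have curvature less than $2Q$. Hence
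\begin{equation}\label{region}
|\Riem|(x,t)\leq4Q\qquad\mbox{if}\quad\bar t-\tfrac\alpha{2Q}\leq t\leq\bar t,\quad d_t(x,x_0)\leq\bar d+AQ^{-1/2}.
\end{equation}
Let $x\in B_{\bar t}(\bar x,\unm AQ^{-1/2})$ and run time backwards from $\bar t$. As long as $d_t(x,x_0)\leq\bar d+(A-1)Q^{-1/2}$, the balls of radius $Q^{-1/2}$ about $x$ and $x_0$ lie in the region (\ref{region}), and (b) gives $\ddt d_t(x,x_0)\geq-C_nQ^{1/2}$. If $A$ is large in terms of $n$ and $\alpha$, this condition therefore persists on the whole time interval.

After parabolic rescaling by $Q$, we have a flow with $|\Riem|\leq4$ on $B_0(\bar x,A/2)\times[-\alpha/2,0]$ and $|\Riem|(\bar x,0)=1$. It satisfies $\mu(\cdot,\tau)\geq-\delta$ for $\tau\leq\alpha$. For $\delta\leq1$, this entropy bound gives a lower bound on the volume of $B_0(\bar x,1)$ depending only on $n$ and $\alpha$ \cite[Section 4]{Prl}.

If the theorem fails, we can do this with $\delta\to0$ and $A\to\infty$. By \cite{Hml}, a subsequence converges to a complete flow $g_\infty(t)$, $t\in(-\alpha/2,0]$, of bounded curvature, with $|\Riem|(x_\infty,0)=1$. Test functions have compact support, so $\mu(g_\infty(t),\tau)\geq0$ for $\tau\leq\alpha$.

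Let $p=(4\pi\tau)^{-n/2}e^{-f}$, $\tau=-t$, be the conjugate heat kernel of $g_\infty$ based at $(x_\infty,0)$, and let
$$
v:=\big(\tau(2\Delta f-|\nabla f|^2+\scalar)+f-n\big)p .
$$
Since the curvature is bounded, Perelman's results \cite[Section 9]{Prl} apply by \cite{ChaTamYu}: $v\leq0$, $\int v=\wca(g_\infty(t),\sqrt p,\tau)$, and
$$
(-\partial_t-\Delta+\scalar)v=-2\tau\big|\ricci+\nabla^2f-\tfrac1{2\tau}g_\infty\big|^2p .
$$
As $\int v\geq\mu(g_\infty(t),\tau)\geq0$, we get $v\equiv0$, and so $\ricci+\nabla^2f=\frac1{2\tau}g_\infty$. On compact intervals of $\tau>0$ the field $\nabla f$ then has linear growth, and its flow shows that the metrics $\tau^{-1}g_\infty(-\tau)$ are all isometric. Thus $\tau\sup|\Riem(g_\infty(-\tau))|$ is constant. It tends to $0$ with $\tau$, so $g_\infty$ is flat, a contradiction.
\end{proof}

The entropy hypothesis holds at small scales for metrics of bounded geometry. This is well known, and we include a proof.

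\begin{lemma}\label{lsi}
If $g$ is complete, with bounded curvature and positive injectivity radius, then $\liminf_{\tau\to0}\mu(g,\tau)\geq0$.
\end{lemma}

\begin{proof}
Fix a small $\epsilon>0$ and choose $r$ so small that all balls of radius $3r$ are $(1+\epsilon)$-bi-Lipschitz to Euclidean balls. They then satisfy an almost Euclidean isoperimetric inequality. Symmetrization and the Euclidean logarithmic Sobolev inequality give
\begin{equation}\label{local}
\int\big(4\tau|\nabla v|^2-v^2\log v^2\big)\geq\Big(\tfrac n2\log(4\pi\tau)+n-C_n\epsilon\Big)\int v^2
\end{equation}
for every Lipschitz $v$ supported in such a ball with $\int v^2\leq1$.

Let $\{p_j\}$ be a maximal $r$-separated set. Each point lies in at most $N=N(n)$ of the balls $B(p_j,3r)$. Given $w$ with $\int w^2=1$, averaging over $\rho\in[r,2r]$ yields a radius $\rho$ such that the union $U$ of the annuli $\{\rho\leq d(\cdot,p_j)\leq\rho+\epsilon r\}$ has $\int_Uw^2\leq N\epsilon$. Let $a_j$ equal $0$ inside the $j$-th annulus and $\pi/2$ outside it, and be affine in $d(\cdot,p_j)$ on it. Set $\chi_j:=\cos a_j\prod_{i<j}\sin a_i$. Then
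$$
\sum\chi_j^2=1,\qquad\sum|\nabla\chi_j|^2\leq N\Big(\frac\pi{2\epsilon r}\Big)^2,\qquad\sum\chi_j^2\log\chi_j^2\geq-(\log N)\,1_U .
$$
Summing (\ref{local}) over $v=\chi_jw$ gives $\wca(g,w,\tau)\geq-C_n'\epsilon-C(g,\epsilon)\tau$.
\end{proof}

\subsection{Strong uniqueness}
A complete metric $g_0$ of bounded curvature has a unique maximal Ricci flow $\tilde g(t)$, $t\in[0,\tilde T)$, that is complete and has bounded curvature on compact time intervals \cite{Shi,ChnZhu}.

\begin{theorem}\label{uniq}
Let $g_0$ be a complete metric of bounded curvature such that $g_0$, or its lift to some covering of $M$, has positive injectivity radius. Then every complete Ricci flow $g(t)$, $t\in[0,T]$, with $g(0)=g_0$ satisfies
$$
g(t)=\tilde g(t),\qquad\forall t\in[0,T]\cap[0,\tilde T).
$$
\end{theorem}

\begin{proof}
By lifting both flows, we may assume that $g_0$ has positive injectivity radius. Lemma \ref{lsi} and Theorem \ref{curv} give $T'\in(0,T]$ such that $|\Riem(g(t))|\leq1/t$ on $(0,T']$.

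Choose $r$ with $|\Riem(g_0)|\leq r^{-2}$. By \cite[Theorem 3.1]{Chn}, if the balls $B_t(x,r)$ are relatively compact, $|\Riem|\leq r^{-2}$ on $B_0(x,r)$ at time $0$, and $|\Riem|\leq1/t$ on $B_t(x,r)$, then $|\Riem|(x,t)\leq C_nr^{-2}$. This applies at every $x\in M$. Thus $g(t)$ has bounded curvature on $[0,T']$, and it agrees with $\tilde g(t)$ for a short time by \cite{ChnZhu}.

For $s<\tilde T$, the metric $\tilde g(s)$ has bounded curvature and is uniformly equivalent to $g_0$, so it again has positive injectivity radius. The argument can therefore be restarted at any time up to which the two flows agree, and the theorem follows.
\end{proof}

\begin{remark}
Theorem \ref{curv} allows $g(0)$ to have unbounded curvature. Complete solutions with $|\Riem|\leq\alpha/t$ are determined by their initial metric \cite{Lee}, so strong uniqueness on $[0,T]$ also holds for all initial metrics as in that theorem.
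\end{remark}

A homogeneous metric has bounded curvature and positive injectivity radius. If its invariant solution has a finite maximal time, then the curvature blows up at every point.

\begin{corollary}\label{hom}
A complete Ricci flow starting at a $G$-invariant metric on a homogeneous space $G/H$ is $G$-invariant, and it does not reach the extinction time of the invariant solution. In particular, a complete Ricci flow starting at the Euclidean metric on $\RR^n$ is static.
\end{corollary}

Combining this with \cite{nil}, we obtain that
\begin{quote}
every complete Ricci flow starting at a simply connected nilmanifold is given by the bracket flow. It thus extends to a type-III solution and, if nonflat, converges to a nilsoliton after rescaling and pull-back by diffeomorphisms.
\end{quote}

\section{Homogeneous Ricci flows at a singular time}\label{fin}

We now describe how the solution in Corollary \ref{hom} ends when it is not immortal. Let $M=G/H$, where $G$ is a connected Lie group and $H$ is compact, and let $o=eH$.

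\begin{theorem}\label{sing}
Let $g(t)$ be a $G$-invariant Ricci flow on $G/H$ with maximal time $T<\infty$. Then there is a unique compact subgroup $H\subset K\subset G$, with $K/H$ connected and of dimension at least $2$, such that the following hold as $t\to T$:
\begin{itemize}
\item[(i)] $g(t)$ converges to the pull-back of a $G$-invariant Riemannian metric $g_T$ on $G/K$.

\item[(ii)] $(T-t)^{-1}g(t)|_{K/H}$ converges to a $K$-invariant metric $g_E$ with $\ricci(g_E)=\unm g_E$.

\item[(iii)] $(M,(T-t)^{-1}g(t),o)$ converges in the pointed $C^\infty$ sense to the product $(K/H,g_E)\times\RR^m$, where $m=\dim G/K$.
\end{itemize}
\end{theorem}

\begin{remark}
Restarting at $g_T$ continues the solution canonically through the singularity. After at most $n/2$ singular times, one reaches either a point or an immortal solution.
\end{remark}

Set $\sigma:=-\log(T-t)$ and $\hat g:=e^\sigma g(t)$, so that $\hat g'=\hat g-2\ricci$, where the prime denotes $d/d\sigma$. Norms and curvatures refer to $\hat g$ unless otherwise stated.

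We use the following result of \cite{Bhm}, which relies on \cite{EndMllTpp,PtrWyl}. The curvature of $\hat g$ is bounded, and along any sequence $\sigma_j\to\infty$, $(M,\hat g,o)$ subconverges smoothly to a nonflat manifold that is locally the product of a flat factor and an Einstein manifold with $\ricci=\unm g$.

It follows that unit balls have volume bounded below, and that the eigenvalues of the Ricci operator $\Ricci$ approach $\{0,\unm\}$. Let $P$ be the spectral projection corresponding to $\unm$. Its rank $k\geq2$ is eventually constant, and
\begin{equation}\label{limits}
\nabla\ricci\to0,\qquad\Riem-\Riem(P\cdot,P\cdot,P\cdot,P\cdot)\to0,\qquad P'\to0 .
\end{equation}
The last limit holds because $\Ricci'=-\Ricci+\Delta\Ricci+2\Riem(\ricci)$, and the right side vanishes on such a product.

Fix a reductive decomposition $\ggo=\hg\oplus\pg$, with $\pg\equiv T_oM$. If $\{X_i\}$ is an orthonormal basis of $\pg$ and $B$ is the Killing form, then \cite[7.39]{Bss}
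\begin{equation}\label{scal}
\scalar=-\unc\sum|[X_i,X_j]_\pg|^2-\unm\sum B(X_i,X_i)-\sum(\tr\ad X_i)^2 .
\end{equation}

\subsection{The shrinking directions}

\begin{lemma}\label{dich}
There is an $\Ad(H)$-invariant subspace $\fg\subset\pg$ of dimension $k$ with the following property. For any complement $\bg$, uniformly on nonzero vectors,
$$
\frac{|v|_{\hat g}}{|v|_{g(0)}}=
\begin{cases}e^{o(\sigma)},&v\in\fg,\\ e^{\sigma/2+o(\sigma)},&v\in\bg.\end{cases}
$$
Moreover, the angles between $\fg$ and the image of $P$, and between $\bg$ and the kernel of $P$, tend to $0$.
\end{lemma}

\begin{proof}
For $0\neq v\in\pg$, let $\theta\in[0,\pi/2]$ be its angle with the image of $P$. By (\ref{limits}), uniformly in $v$,
$$
\theta'=\unc\sin2\theta+o(1),\qquad(\log|v|)'=\unm\sin^2\theta+o(1).
$$
Thus, after some time $\sigma_0$, the condition $\theta>\pi/4$ is preserved and forces $\theta\to\pi/2$. If instead $\theta\leq\pi/4$ for all $\sigma\geq\sigma_0$, then $\theta\to0$, uniformly among such vectors.

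Let $\fg$ be a limit of the images of $P(\sigma_j)$, for some $\sigma_j\to\infty$. Its vectors are of the second kind, so they grow subexponentially. If some $v\notin\fg$ were also of the second kind, then all vectors of $\fg\oplus\RR v$ would grow subexponentially. This is impossible, because this space meets the kernel of $P(\sigma_0)$.

Hence $\fg$ is the space of vectors of subexponential growth, and so it is $\Ad(H)$-invariant. By compactness, all nonzero vectors of $\bg$ have $\theta>\pi/4$ after a common time, which gives the uniformity on $\bg$.
\end{proof}

\begin{lemma}\label{fiber}
$\kg:=\hg\oplus\fg$ is the Lie algebra of a compact subgroup $K\supset H$ with $K/H$ connected. The metrics $y:=\hat g|_{K/H}$ stay in a compact set of $K$-invariant metrics, and $\ricci(y)-\unm y\to0$.
\end{lemma}

\begin{proof}
Since $\hat g\geq e^{-o(\sigma)}g(0)$, the last two sums in (\ref{scal}) are at most $e^{o(\sigma)}$ in absolute value. As $\scalar$ is bounded, the tensor $[\cdot,\cdot]_\pg$ has norm at most $e^{o(\sigma)}$. By Lemma \ref{dich} this forces $[\fg,\fg]_\pg\subset\fg$. Thus $\kg$ is a subalgebra, and $\fg$ defines an invariant foliation $F$ of $M$.

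Regard the second fundamental form of the leaves as the tensor $\II:F\times F\to TM/F$ given by $\II(X,Y)=\nabla_XY$ modulo $F$. Its norm is controlled by that of the bracket, so $|\II|\leq e^{o(\sigma)}$. Its time derivative is given by that of the connection, which tends to $0$ by (\ref{limits}). Norms on $F$ and on $TM/F$ have logarithmic derivatives $o(1)$ and $\unm+o(1)$, respectively. Therefore
$$
|\II|'\geq\big(\unm-o(1)\big)|\II|-o(1).
$$
Unless $|\II|\to0$, this would give exponential growth. Hence $|\II|\to0$, and the Gauss equation and (\ref{limits}) show that the leaves satisfy $\ricci(y)-\unm y\to0$.

The leaves are homogeneous, hence complete, so they are compact by Myers' theorem. Let $K$ be the stabilizer of the leaf through $o$. It is compact, and the leaf is $K/H$.

The volume of $y$ is bounded above by Bishop's inequality. It is also bounded below: the unit tube about the leaf contains a unit ball, and its volume is at most a constant times that of the leaf \cite{HntKrc}. Finally, by \cite[Theorem A]{BhmWngZll}, a sequence of unit volume invariant metrics on $K/H$ has a convergent subsequence if its scalar curvatures are bounded below by a positive constant and its traceless Ricci tensors tend to $0$. This gives the required compactness.
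\end{proof}

From now on $\bg$ is an $\Ad(K)$-invariant complement to $\kg$ in $\ggo$, and $\pg=\fg\oplus\bg$.

\begin{lemma}\label{avg}
If $\bar z$ is the $\Ad(K)$-average of $\hat g|_\bg$, then $\hat g|_\bg=(1+o(1))\bar z$.
\end{lemma}

\begin{proof}
Let $z$ be the quotient inner product on $\ggo/\kg\equiv\bg$. By Lemma \ref{dich}, $z=(1+o(1))\hat g|_\bg$. For $X\in\kg$, let $S(X)$ be the $z$-symmetric part of the action of $\ad X$ on $\ggo/\kg$.

Take orthonormal bases $\{X_i\}$ of $\fg$ and $\{Y_a\}$ of $\fg^\perp$. We compare (\ref{scal}) for $G/H$ and for $K/H$, keeping only the components $\fg\times\fg\to\fg$ and $\fg\times\fg^\perp\to\fg^\perp$ of the bracket. This gives
$$
\scalar(\hat g)\leq\scalar(y)-\sum|S(X_i)|^2-\unm\sum B(Y_a,Y_a).
$$
Both scalar curvatures tend to $k/2$. The $\fg$-component of $Y_a$ has $\hat g$-norm $o(1)$, and its $\bg$-component has bounded $\hat g$-norm. By Lemmas \ref{dich} and \ref{fiber}, both tend to $0$ in any fixed norm, so $B(Y_a,Y_a)\to0$.

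Hence $S(X)\to0$ for all $X\in\fg$, while $S$ vanishes on $\hg$. Every element of $K$ has the form $\exp(X)h$, with $X$ in a fixed bounded subset of $\kg$ and $h\in H$. So $\Ad(K)$ distorts $z$ by factors $1+o(1)$.
\end{proof}

\subsection{Varying the bracket}
Fix an $\Ad(K)$-invariant inner product on $\bg$. Choose $K$-equivariant maps $a(\sigma)\in\mathrm{GL}(\bg)$ with $\bar z=\la a\cdot,a\cdot\ra$, in such a way that $D:=a'a^{-1}$ is symmetric; this amounts to solving an ODE.

We transport the metric and the Lie bracket of $\ggo$ by the map $I_\kg\oplus a$. The metric becomes
$$
\gamma=\begin{pmatrix}y&\omega\\ \omega^t&I+\xi\end{pmatrix},
$$
where $\xi$ has zero $K$-average, and $x:=(\omega,\xi)\to0$ by Lemmas \ref{dich} and \ref{avg}. Only the $\bg\times\bg$ component of the bracket changes, and $\|a^{\pm1}\|=e^{\pm\sigma/2+o(\sigma)}$. So the bracket becomes
$$
\lambda_\sigma=\lambda_\infty+O(e^{-\sigma/3}),
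$$
where $\lambda_\infty$ is the bracket of the semidirect product $\kg\ltimes\bg$ with $\bg$ abelian. The Ricci tensor depends smoothly on the bracket and the inner product \cite[7.38]{Bss}, so up to an error $O(e^{-\sigma/3})$ it may be computed with $\lambda_\infty$.

The homogeneous space defined by $\lambda_\infty$ is $K/H\times\bg$, with translation invariant metric. Here $\omega$ is a $K$-equivariant $\bg$-valued $1$-form on $K/H$, and $\xi$ is a $K$-equivariant function on $K/H$ of mean zero and constant trace. At $x=0$ the metric is a product, and the first variation of the Ricci tensor \cite[1.174]{Bss} gives
$$
\ricci=\begin{pmatrix}\ricci(y)&\unm d^*d\omega\\ \unm(d^*d\omega)^t&\unm d^*d\xi\end{pmatrix}+O(|x|^2),
$$
where $d^*$ is the codifferential of $y$.

Write $e(\sigma):=|x|^2+e^{-\sigma/3}$. The flow equation reads $\gamma'=\gamma-2\ricci-(D\gamma+\gamma D)$, with $D$ extended by zero on $\fg$. Averaging its $\bg\times\bg$ block over $K$ shows that $D=\unm I+O(e)$. Consequently,
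\begin{equation}\label{system}
y'=y-2\ricci(y)+O(e),\qquad x'=L_yx+O(e),
\end{equation}
where $L_y(\omega,\xi):=\big(\unm\omega-d^*d\omega,\,-d^*d\xi\big)$.

\begin{lemma}\label{decay}
$x=O(e^{-c\sigma})$ for some $c>0$.
\end{lemma}

\begin{proof}
The operator $L_y$ acts on a fixed finite dimensional space, depends smoothly on $y$, and is self-adjoint for the $L^2$ inner product of $y$. For large $\sigma$ we have $\ricci(y)\geq\frac38y$. By Bochner's formula, $d^*d\geq\frac38$ on functions of mean zero and $d^*d\geq\frac34$ on coclosed $1$-forms, while $d^*d=0$ on exact ones. Hence $|L_yx|\geq\unc|x|$.

Since $y'\to0$, the function $q:=\la L_yx,x\ra$ eventually satisfies
$$
q'\geq\tfrac1{10}|x|^2-Ce^{-2\sigma/3},\qquad|q|\leq C|x|^2,\qquad q\to0 .
$$
So $J(\sigma):=\int_\sigma^\infty|x|^2$ is finite and satisfies $J\leq C(-J'+e^{-2\sigma/3})$, which implies that it decays exponentially. By (\ref{system}), $|(|x|^2)'|\leq C(|x|^2+e^{-2\sigma/3})$, and thus $|x|^2\leq C(J+e^{-2\sigma/3})$.
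\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{sing}]
By Lemma \ref{decay}, $e=O(e^{-c\sigma})$ for some $c>0$. Thus $D-\unm I$ is integrable, and $e^{-\sigma/2}a$ converges to an invertible $K$-equivariant map $a_\infty$. It follows that $g(t)=e^{-\sigma}\hat g$ converges to the form that has kernel $\fg$ and equals $\la a_\infty\cdot,a_\infty\cdot\ra$ on $\bg$. This proves (i). The kernel determines $K$.

The function $\Phi(y):=\scalar(y)+\unm\log\det y$ is analytic, and its gradient for the natural metric on the space of inner products is $\unm y-\ricci(y)$. By (\ref{system}),
$$
y'=2\nabla\Phi+O(e^{-c\sigma}).
$$
By Lemma \ref{fiber}, the limit set of $y$ is a compact connected set of critical points, so $\Phi$ takes a single value $\Phi_\infty$ on it. The \L ojasiewicz inequality \cite{Ljs} provides $\theta\in[\unm,1)$ such that $|\Phi-\Phi_\infty|^\theta\leq C|\nabla\Phi|$ near this set.

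For a large constant $C_1$, the function $E:=\Phi_\infty-\Phi(y)+C_1e^{-2c\sigma}$ tends to $0$ and eventually satisfies
$$
-E'\geq|\nabla\Phi|^2+e^{-2c\sigma}.
$$
In particular $E>0$. Since also $E^\theta\leq C(|\nabla\Phi|+e^{-c\sigma})$, we get $|y'|\leq-C(E^{1-\theta})'$. The curve $y$ therefore has finite length, and (ii) follows.

Finally, consider the maps $K/H\times\bg\to M$, $(p,v)\mapsto\exp(a^{-1}v)\cdot p$. As $a^{-1}\to0$, they are open embeddings on any given bounded open set once $\sigma$ is large. The pull-back of $\hat g$ is a smooth function of the point, of $\lambda_\sigma$ and of $\gamma$. Since $\lambda_\sigma\to\lambda_\infty$ and $\gamma\to g_E\oplus I$, it converges to the product metric in $C^\infty$ uniformly on compact sets. This proves (iii).
\end{proof}

\end{document}
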